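# Smooth optimal transport in the presence of conjugate points

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed Riemannian manifold of dimension two or three, optimal maps between smooth positive densities are always smooth if and only if the weak Ma–Trudinger–Wang condition holds. In every dimension they are smooth if the cross-curvature is nonnegative, which proves a conjecture of Kim and McCann. Both results follow from a maximum principle that keeps optimal maps away from conjugate points. On the same manifolds, all Cournot–Nash equilibria with smooth data are smooth, however large the interaction.

## 1. Introduction

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, and let $c=d^2/2$. Let $\mathcal G\subset TM$ be the compact set of $(x,p)$ with $d(x,\exp_xp)=|p|$. Let $\mathcal I\subset\mathcal G$ be the open set of vectors whose geodesics minimize beyond time one.

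The *multiplicity* of $(x,p)\in\mathcal G$ is $k=\dim\ker d_p\exp_x\le n-1$. The vectors with $k\geq1$ form the compact set $\mathcal K$ of *conjugate cut vectors*.

On $\mathcal I$ put
$$A(x,p)=\nabla_x^2c(x,y)\big|_{y=\exp_xp},\qquad \mathfrak S(\xi,\eta)=-\frac{d^2}{ds^2}\Big|_{s=0}A(x,p+s\eta)(\xi,\xi).$$
Up to a positive factor, $\mathfrak S$ is the *cross-curvature*. The weak Ma–Trudinger–Wang condition [MTW, TW], written **MTW** below, requires $\mathfrak S(\xi,\eta)\ge0$ for $\xi\perp\eta$.

For probability measures $\mu=f\,\mathrm{vol}$ and $\nu=g\,\mathrm{vol}$ there is a unique optimal map, of the form $T=\exp\nabla u$ [Mc]. The question is on which manifolds $T$ is smooth whenever $f,g$ are smooth and positive.

### Previous results

MTW is necessary: if it fails, some smooth positive densities have a discontinuous optimal map (Loeper [L1]; see also [V, Chapter 12] and [FRV]). Two recent preprints [O1, O2] show that MTW implies convexity of the injectivity domains and bi-Hölder continuity of $T$. They do not give higher regularity.

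For higher regularity one must keep $T(x)$ away from the cut locus of $x$, and the difficulty lies at conjugate points [DF]. To my knowledge, smoothness for all smooth positive densities was known in the following cases, and on their quotients by coverings:

- flat tori [Co], round spheres [DL, L2], and products of round spheres [FKM];
- certain submersion quotients of spheres [KM], and positively curved symmetric spaces [De];
- metrics close to the round sphere ([De, GY], building on [DG]);
- manifolds with strict MTW and $\mathcal K=\emptyset$ [LV].

Loeper and Villani [LV] conjectured that strict MTW suffices for regularity. Kim and McCann [KM] constructed a large class of manifolds with $\mathfrak S\geq0$ and conjectured regularity on them.

### New results

Let $\mathcal K^*\subset\mathcal K$ be the set of vectors with $n/2\le k\le n-2$. It is empty when $n\le3$.

**Theorem 1.** *Assume MTW. Assume also that each point of $\mathcal K^*$ has a neighbourhood in which $\mathfrak S(\xi,\eta)\ge-C|\xi|^2|\eta|^2$ on $\mathcal I$, for some $C$. Then for all smooth positive probability densities $f,g$, the optimal map $T=\exp\nabla u$ is a $C^\infty$ diffeomorphism and $T(x)\notin\operatorname{Cut}(x)$ for all $x$.*

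*Suppose moreover that*
$$|\nabla\log f|,\ |\nabla\log g|\le K,\qquad \nabla^2\log f\ge-K,\qquad\nabla^2\log g\le K.\tag{1.1}$$
*Then $\|\nabla u\|_{C^{1,\alpha}}\le C$, and the graph of $\nabla u$ lies in a compact subset of $\mathcal I$. This subset and the constants $\alpha,C>0$ depend only on $M$ and $K$.*

Together with Loeper's theorem this gives the following.

**Corollary 2.**

1. *If $n\le3$, all optimal maps between smooth positive densities are smooth if and only if MTW holds.*
2. *The same equivalence holds in any dimension if every conjugate cut vector has multiplicity less than $n/2$ or equal to $n-1$.*
3. *On every closed manifold with nonnegative cross-curvature, these maps are smooth.*

Part 1 proves the smoothness conjectured by Loeper and Villani in dimensions two and three, without strictness. Part 3 proves the conjecture of Kim and McCann. I do not prove that MTW alone suffices when $n\ge4$. The one case left open is that of a point of $\mathcal K^*$ near which $\mathfrak S$ is unbounded below.

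For the application to games, let $\mu=f\,\mathrm{vol}$ be smooth and positive, and let $\phi\in C^\infty(M\times M)$. Let $\chi:(0,\infty)\to\mathbb R$ be a smooth increasing diffeomorphism, with $\chi(0):=-\infty$. Following Blanchet and Carlier [BC], a *Cournot–Nash equilibrium* is a plan $\pi$ with marginals $\mu$ and some $\nu=g\,\mathrm{vol}$ such that, for a continuous function $\varphi$,
$$c(x,y)+\chi(g(y))+\int\phi(y,z)\,d\nu(z)\ge\varphi(x)\tag{1.2}$$
for all $x$ and almost all $y$, with equality $\pi$-almost everywhere.

**Theorem 3.** *If $M$ is as in Theorem 1, equilibria exist. Every equilibrium has a smooth positive density $g$ and is carried by the graph of a smooth diffeomorphism.*

Warren [W] obtained a smooth equilibrium on the round sphere under a smallness condition on a symmetric interaction. Theorem 3 needs neither smallness nor symmetry.

### Method

We start from the weighted Laplacian form of the linearized equation used in [W], and apply it to functions on $TM$. Near a conjugate cut vector, the singularity of $c$ is encoded by a smooth $k\times k$ matrix $R$.

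If $k<n/2$, the Borsuk–Ulam theorem removes the orthogonality constraint in MTW and shows that $R$ is almost concave. If $k=n-1$, we build a strict barrier from a quartic model of the cost. The results of [O1, O2] are not used.

## 2. The linearized operator on phase space

For $\omega=(x,p)\in TM$, put $y=\exp_xp$ and let $q\in T_yM$ be minus the final velocity of the geodesic. The reversal $(x,p)\mapsto(y,q)$ is a smooth involution preserving $\mathcal G$, $\mathcal I$ and multiplicities.

For a function $\Phi$ on $TM$, write $\Phi_p,\Phi_{pp}$ for its gradient and Hessian in $p$ with $x$ fixed. Write $\Phi_q,\Phi_{qq}$ for those in $q$ with $y$ fixed. Put
$$J=d_p\exp_x,\qquad H=|p|^2/2=|q|^2/2.$$
On $\mathcal I$ we have $d_q\exp_y=J^T$, because $-J^{-1}$ is the mixed Hessian of $c$.

Call $u\in C^\infty(M)$ a *regular potential* if:

- the graph of $\nabla u$ lies in $\mathcal I$;
- $w:=\nabla^2u+A(x,\nabla u)$ is positive definite;
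- each $x$ minimizes $u+c(\cdot,Tx)$, where $T=\exp\nabla u$.

Then $dT=Jw$. So $T$ is a covering map homotopic to the identity, and hence a diffeomorphism. It is optimal between any $\mu$ and $\nu=T_\#\mu$.

The function $v(Tx)=-u(x)-c(x,Tx)$ is a regular potential for $T^{-1}$, with $\nabla v=q$. Put $\bar w=\nabla^2v+A(y,\nabla v)$. Then $(dT)^{-1}=J^T\bar w$, so
$$w^{-1}=J^T\bar wJ,\qquad T^*\bar w=w.\tag{2.1}$$

For smooth positive $\mu$ and $\nu=T_\#\mu$, define
$$Lh=\operatorname{div}_\mu(w^{-1}\nabla h),\qquad|\nabla h|_w^2=\langle w^{-1}\nabla h,\nabla h\rangle .$$
Varying $u$ by $h$ varies $T$ by $J\nabla h=dT(w^{-1}\nabla h)$. Hence $L$ is the linearization of $u\mapsto\log(T^*\nu/\mu)$, with $\mu,\nu$ fixed.

We regard a function $\Phi$ on $TM$ as the function $\Phi(x,\nabla u(x))$ on $M$.

**Lemma 4.** $\ L\Phi=\operatorname{div}_\mu\big[\Phi_p(x,\nabla u)\big]+\operatorname{div}_\nu\big[\Phi_q(y,\nabla v)\big]\circ T$.

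*Proof.* On $\mathcal I$ write $\Phi=\hat\Phi(x,y)$. Then $\Phi_p=J^T\nabla_y\hat\Phi$ and $\Phi_q=J\nabla_x\hat\Phi$. Therefore
$$w^{-1}\nabla[\hat\Phi(x,Tx)]=w^{-1}\nabla_x\hat\Phi+J^T\nabla_y\hat\Phi=(dT)^{-1}\Phi_q+\Phi_p .$$
Take divergences and use $T_\#\mu=\nu$. ∎

The same structure underlies the five gradients inequality of [DMSV].

Fix $K$. Call a regular potential *admissible* if it transports $f$ to $g$, where $|\nabla\log f|,|\nabla\log g|\le K$. Let $\Sigma\subset\mathcal G$ be the closure of the union of the graphs of $\nabla u$ over all admissible $u$. Constants below do not depend on the admissible potential.

By semiconcavity of $c$, we can fix $\Lambda$ with $A\le(\Lambda-1)I$ on $\mathcal I$. Put
$$U=\nabla^2u+\Lambda I\ge w+I,\qquad V=\nabla^2v+\Lambda I\ge\bar w+I,\qquad\mathcal T=\operatorname{tr}U+\operatorname{tr}V .$$
For each fixed smooth $\Phi$, Lemma 4 gives
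$$L\Phi=\operatorname{tr}(U\Phi_{pp})+\operatorname{tr}(V\Phi_{qq})+O(1),\qquad\text{in particular}\quad LH=\mathcal T+O(1).\tag{2.2}$$

The main step is the following statement, proved in Sections 3–5.

**Proposition 5.** *Under the hypotheses on $M$ in Theorem 1, $\Sigma\cap\mathcal K=\emptyset$.*

We use the maximum principle in this form.

**Lemma 6.** *Let $\mathcal D\subset TM$ be a compact neighbourhood of $\omega_0$. Let $\Psi$ be smooth, with $\Psi(\omega_0)=0$ and $\Psi>0$ on $\Sigma\cap\partial\mathcal D$. If $L\Psi<0$ in $\mathcal D$ along every admissible graph, then $\omega_0\notin\Sigma$.*

*Proof.* By compactness, $\Psi$ has a positive lower bound on $\Sigma\cap\partial\mathcal D$. On an admissible graph passing close enough to $\omega_0$, the minimum of $\Psi$ over $\mathcal D$ is therefore interior. At that point $L\Psi\ge0$. ∎

## 3. The cost near a conjugate cut vector

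Fix $\omega_0=(x_0,p_0)\in\mathcal K$, with multiplicity $k$, reversal $(y_0,q_0)$ and midpoint $m_0$. The broken action
$$\mathcal P(x,y,m)=2c(x,m)+2c(m,y)$$
is at least $c(x,y)$, with equality exactly at midpoints of minimizing geodesics. It is smooth near $(x_0,y_0,m_0)$, where its critical points in $m$ are midpoints of geodesics. At such a point, the kernel of $\mathcal P_{mm}$ consists of the midpoint values of the Jacobi fields vanishing at both ends.

Take normal coordinates $m=(z,m')$ at $m_0$, with $z\in\mathbb R^k$ spanning this kernel and $m'$ its orthogonal complement. The geodesic of $\omega_0$ lies in $\{z=0\}$. Minimizing locally in the nondegenerate variable $m'$ gives a smooth function $P(x,y,z)\ge c(x,y)$.

Each $\omega$ near $\omega_0$ determines $(x,y,z)$ smoothly, and
$$P_z=0,\qquad p=-\nabla_xP,\qquad q=-\nabla_yP,\qquad H=P.\tag{3.1}$$
Define smooth functions of $\omega$ by
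$$R=P_{zz},\qquad E=P_{zx},\qquad\bar E=P_{zy},\qquad A_0=\nabla_x^2P .$$
They have the following properties near $\omega_0$.

- $R(\omega_0)=0$.
- The $k\times n$ matrices $E,\bar E$ have rank $k$, since the two half geodesics are nonconjugate.
- On $\mathcal G$, the point $z$ minimizes $P(x,y,\cdot)$. Thus $R\ge0$ there, and $\dim\ker R$ is the multiplicity.

On $\mathcal I$ we have $R>0$ and
$$A=A_0-E^TR^{-1}E,\qquad c_{yx}=P_{yx}-\bar E^TR^{-1}E.\tag{3.2}$$
Write $|R|$ for the Frobenius norm. Since $U\ge\Lambda I-A$ and $\mathcal T\ge1$, every admissible graph satisfies
$$|R|\,\mathcal T\ge1/C\quad\text{near }\omega_0.\tag{3.3}$$

Let a subscript $\eta$ denote differentiation in $p$ in the direction $\eta$. Differentiating (3.2) twice shows that, if $E\xi=R\zeta$, then
$$\mathfrak S(\xi,\eta)=2\langle R^{-1}X,X\rangle-Y,\tag{3.4}$$
where
$$X(\xi,\eta)=E_\eta\xi-R_\eta\zeta,\qquad Y(\xi,\eta)=R_{\eta\eta}(\zeta,\zeta)-2\langle E_{\eta\eta}\xi,\zeta\rangle+(A_0)_{\eta\eta}(\xi,\xi).$$

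We also need the radial derivative $\partial_r=p\cdot\partial_p$ of $R$. Differentiating $|\nabla_yc|^2=2c$ twice in $x$ gives
$$\partial_rA(\xi,\xi)=A(\xi,\xi)-|c_{yx}\xi|^2.$$
Insert $\xi=E^+R\zeta$, where $E^+=E^T(EE^T)^{-1}$, and let $\omega\to\omega_0$ in $\mathcal I$. By (3.2),
$$\partial_rR(\omega_0)=-\bar E\bar E^T<0.\tag{3.5}$$
So there is $t_0>0$ with the following property. If $\omega=(x,p)\in\mathcal I$ is near $\omega_0$ and $|R(\omega)|\le t\le t_0$, then
$$\omega_t:=(x,(1-t)p)\in\mathcal I,\qquad C^{-1}tI\le R(\omega_t)\le CtI.\tag{3.6}$$

Finally, put $\varrho=|\omega-\omega_0|^4$ in a chart of $TM$.

## 4. Low multiplicity, or cross-curvature bounded below

In this section assume one of the following:

- **(a)** $\mathfrak S\ge-C|\xi|^2|\eta|^2$ near $\omega_0$ and near its reversal;
- **(b)** MTW holds and $k<n/2$.

**Lemma 7.** *On $\mathcal I$ near $\omega_0$, every unit vector $\eta$ satisfies*
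$$R_{\eta\eta}\le C\big(|R|+|R_\eta|\big)I .$$
*The same holds for derivatives in $q$.*

*Proof.* By symmetry it suffices to treat $p$. Put $t=|R|+|R_\eta|$. The claim is trivial if $t>t_0$.

Otherwise replace $\omega$ by $\omega_t$. This changes $R_{\eta\eta}$ by $O(t)$. At the new point, $|R|+|R_\eta|\le Ct$ and $R^{-1}\le (C/t)I$.

Fix a unit vector $\zeta$ and put $\xi_0=E^+R\zeta=O(t)$. Then
$$X(\xi_0,\eta)=O(t),\qquad Y(\xi_0,\eta)=R_{\eta\eta}(\zeta,\zeta)+O(t).$$
It remains to show that $Y(\xi_0,\eta)\le Ct$. In case (a) this follows from (3.4).

In case (b), replace $\eta$ by $-\eta$ if necessary, so that $\kappa:=\langle\xi_0,\eta\rangle\ge0$. Note that $\kappa\le Ct$. If $\kappa=0$, MTW applies directly, so assume $\kappa>0$.

For a unit vector $\alpha\in\ker E$, put
$$\xi_s=\xi_0+s\alpha,\qquad\eta_s=\eta-s\alpha .$$
Then $E\xi_s=R\zeta$. Since $\xi_0\perp\ker E$,
$$\langle\xi_s,\eta_s\rangle=\kappa+s\langle\alpha,\eta\rangle-s^2 .$$
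This polynomial has bounded roots $s_-<0<s_+$, with $|s_-s_+|=\kappa$.

Expand
$$X(\xi_s,\eta_s)=X(\xi_0,\eta)+sX_1(\alpha)+s^2X_2(\alpha).$$
Here $X_1$ is linear in $\alpha$ and $X_2$ is quadratic, both with bounded coefficients. At either root,
$$X(\xi_s,\eta_s)=X(\xi_0,\eta)+\kappa X_2(\alpha)+s\big[X_1(\alpha)+\langle\alpha,\eta\rangle X_2(\alpha)\big].$$

The bracket is an odd continuous map from the unit sphere $S^{n-k-1}$ of $\ker E$ to $\mathbb R^k$. Since $n-k-1\ge k$, the Borsuk–Ulam theorem provides an $\alpha$ at which it vanishes.

For this $\alpha$ we have $X=O(t)$ at both roots. MTW and (3.4) then give $Y(\xi_{s_\pm},\eta_{s_\pm})\le Ct$. The function $s\mapsto Y(\xi_s,\eta_s)$ is a polynomial of degree at most four with bounded coefficients. Linear interpolation between the roots gives
$$Y(\xi_0,\eta)\le Ct+C|s_-s_+|\le C't.\qquad∎$$

**Lemma 8.** *Along every admissible graph, near $\omega_0$,*
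$$LR\le C_1\big(|R|\,\mathcal T+\sqrt{\mathcal T}\,|\nabla R|_w\big)I,$$
*where $L$ acts entrywise and $C_1\geq1$ is a constant.*

*Proof.* Let $e_i$ be an orthonormal eigenbasis of $U$, with eigenvalues $U_i>0$. The derivative of $R(x,\nabla u)$ in the direction $e_i$ is $U_iR_{e_i}+O(1)$. Since $w(e_i,e_i)\le\mathcal T$,
$$U_i|R_{e_i}|\le\sqrt{\mathcal T}\,|\nabla R|_w+C .$$
Lemma 7 now gives
$$\sum_iU_iR_{e_ie_i}\le C\big(|R|\mathcal T+\sqrt{\mathcal T}|\nabla R|_w+1\big)I.$$
By (2.1), the same bound holds for the $V$ term in (2.2). Absorb the constant terms using (3.3). ∎

**Lemma 9.** *The point $\omega_0$ cannot be a maximum point of $H$ on $\Sigma\cap\mathcal K$.*

*Proof.* Suppose it is. Put
$$N=(kC_1)^2,\qquad\varepsilon=\frac1{8N},\qquad\tilde H=H-H(\omega_0)-\varrho .$$
By (2.2) and (3.3), we can choose a small closed ball $\mathcal B$ about $\omega_0$ on which Lemma 8 holds, $L\tilde H\ge\mathcal T/2$, and $|\tilde H|<\varepsilon/2$. For $\theta>0$ define
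$$\Psi=\operatorname{tr}R-\frac N{2\theta}|R|^2-\theta\tilde H,\qquad\mathcal D=\mathcal B\cap\{|R|\le\varepsilon\theta\}.$$

On $\mathcal D\cap\mathcal G$ we have $0\le I-NR/\theta\le I$. Along an admissible graph in $\mathcal D$, therefore,
$$\begin{aligned}L\Psi&=\operatorname{tr}\big[(I-NR/\theta)LR\big]-\frac N\theta|\nabla R|_w^2-\theta L\tilde H\\&\le kC_1\varepsilon\theta\,\mathcal T+kC_1\sqrt{\mathcal T}\,|\nabla R|_w-\frac N\theta|\nabla R|_w^2-\frac\theta2\mathcal T\\&\le\Big(\frac18+\frac14-\frac12\Big)\theta\,\mathcal T<0 .\end{aligned}$$

For the boundary values, note that $\Psi\ge|R|/2-\theta\tilde H$ on $\mathcal D\cap\mathcal G$. This is positive where $|R|=\varepsilon\theta$.

A point of $\Sigma\cap\partial\mathcal B$ with $R=0$ belongs to $\Sigma\cap\mathcal K$, so $\tilde H<0$ there. Hence $|R|$ has a positive lower bound on the compact set $\Sigma\cap\partial\mathcal B\cap\{\tilde H\ge0\}$.

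For small $\theta$ it follows that $\Psi>0$ on $\Sigma\cap\partial\mathcal D$. Lemma 6 gives $\omega_0\notin\Sigma$, a contradiction. ∎

## 5. Multiplicity $n-1$

**Lemma 10.** *If MTW holds and $k=n-1$, then $\omega_0\notin\Sigma$.*

We will construct a smooth function $\Phi$ near $\omega_0$ such that:

1. $\Phi\ge0$ on $\mathcal G$, and $\Phi(\omega_0)=0$;
2. at $\omega_0$, the vectors $\Phi_p$ and $\Phi_q$ are negative multiples of $p_0$ and $q_0$;
3. at $\omega_0$, $\Phi_{pp}$ is negative definite on $p_0^\perp$, and $\Phi_{qq}$ is negative definite on $q_0^\perp$.

This suffices. For large $N$, the function $\Psi=\Phi-N\Phi^2+\varrho$ has negative definite $\Psi_{pp}$ and $\Psi_{qq}$ near $\omega_0$, and $\Psi\ge\varrho$ on $\mathcal G$ there. By (2.2) and (3.3), $L\Psi\le C-\mathcal T/C<0$ near $\omega_0$, so Lemma 6 applies.

### 5.1. Normal form

Scale the metric so that $|p_0|=1$. Take normal coordinates $(x',x_n)$ at $x_0$ and $(y',y_n)$ at $y_0$, with $\partial_{x_n}=p_0$ and $\partial_{y_n}=q_0$.

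When $x'=y'=0$, the point $z=0$ is critical for $P$, with value $\frac12(1-x_n-y_n)^2$. Thus $Ep_0=\bar Eq_0=0$ at $\omega_0$. After linear changes of $x'$ and $y'$, we may assume $E=\bar E=(I,0)$ there.

Give $z$ weight 1, give $x_n,y_n$ weight 2, and give $x',y'$ weight 3. Since $P(0,0,\cdot)$ has a minimum with zero Hessian at $0$, Taylor's formula reads
$$P=\tfrac12-x_n-y_n+P_0+(\text{terms of weight}\ge5),$$
$$P_0=\tfrac12(x_n+y_n)^2+z\cdot(x'+y')+\tfrac12x_nG_0(z)+\tfrac12y_nG_1(z)+Q(z).\tag{5.1}$$
Here $Q\ge0$ is a quartic form. The quadratic forms $G_0,G_1$ are positive definite by (3.5) and its reversal. Let $W=D^4Q$, so that $Q(z)=W(z,z,z,z)/24$.

The lines through $p_0$ orthogonal to $p_0$ are given by the covectors $p(s)=(-s\eta,1)$, with $\eta\in\mathbb R^{n-1}$. Along such a line, linearizing (3.1) gives $\dot y(0)=0$ and $\dot z(0)=\eta$. The equations $P_z=0$ and $-P_{x_n}=1$ then give
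$$z=s\eta+O(s^2),\qquad y'=O(s^3),\qquad y_n=-\tfrac12s^2G_0(\eta)+O(s^3).\tag{5.2}$$
Along the radial line $p=(1-t)p_0$ we have $z=0$, $y'=0$ and $y_n=t$.

### 5.2. The case of a second minimizing geodesic

Suppose another minimizing geodesic joins $x_0$ to $y_0$. Let $m_1$ be its midpoint and $q_1\ne q_0$ its reversed velocity. Put
$$\Phi=\mathcal P(x,y,m_1)-H.$$
Property 1 is clear. Along the lines above, $\Phi$ equals $(1-\langle q_0,q_1\rangle)y_n$, up to $O(s^3)$ and $O(t^2)$ respectively. This gives properties 2 and 3 in $p$, and the argument in $q$ is symmetric.

From now on, assume that the minimizing geodesic is unique.

### 5.3. The model inherits MTW

Let $B=x_nG_0+y_nG_1$ be any positive definite real combination of $G_0$ and $G_1$. Suppose that $z$ is the unique global minimizer of
$$Z\mapsto Q(Z)+\tfrac12B(Z)-(DQ(z)+Bz)\cdot Z,\tag{5.3}$$
and that $R_0=B+D^2Q(z)$ is positive definite. We claim that
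$$W(\zeta,\zeta,\eta,\eta)-G_0(\eta)G_1(\zeta)\le2\,\big|aG_0\eta-bG_1\zeta-W(z,\eta,\zeta,\cdot)\big|^2_{R_0^{-1}}\tag{5.4}$$
for all $\zeta,\eta\in\mathbb R^{n-1}$ and all real $a,b$ with $ab=-R_0(\zeta,\eta)$. Here $|X|^2_{R_0^{-1}}=\langle R_0^{-1}X,X\rangle$.

Take $x'=0$ and $y'=-DQ(z)-Bz$, and work in a small neighbourhood of this point $(x,y)$. Put $\delta_rx=(r^3x',r^2x_n)$, and define $\delta_ry$ likewise.

By uniqueness, all minimizing geodesics from $\delta_rx$ to $\delta_ry$ approach that of $\omega_0$ as $r\to0$. So the cost is the minimum of $P$ over $Z$ near $0$, and the minimizers tend to $0$. Since $P(0,0,Z)\ge P(0,0,0)$,
$$P(\delta_rx,\delta_ry,Z)-P(\delta_rx,\delta_ry,0)\ge\tfrac12r^2B(Z)-C\big(r^3|Z|+r^2|Z|^3\big).$$
Every minimizer therefore satisfies $|Z|\le Cr$.

Rescale $Z$ by $r$. By (5.1) and the implicit function theorem, the minimizer is unique and nondegenerate for small $r$. Moreover,
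$$r^{-4}\big[c(\delta_rx,\delta_ry)-\tfrac12+r^2(x_n+y_n)\big]\longrightarrow c_0:=\min_ZP_0(x,y,Z)$$
smoothly near the chosen point.

MTW is invariant under separate coordinate changes in $x$ and $y$, addition of functions of one variable, and multiplication by positive constants [L1]. The momentum of $c_0$ is
$$p=\big(-z,\ -x_n-y_n-\tfrac12G_0(z)\big).$$
At fixed $x$, both $p$ and $y$ are locally parametrized by $(z,y_n)$. So the mixed Hessian of $c_0$ is invertible, and MTW passes to the limit.

Now apply (3.4) to $c_0$. Here $A_0$ is constant and $E\xi=\xi'+aG_0z$ for $\xi=(\xi',a)$. Choose $\xi'$ so that $E\xi=R_0\zeta$.

Consider the straight line in $p$ with $\dot z=\eta$ and $\dot y_n=b$. Along it $\ddot z=0$ and $\ddot y_n=-G_0(\eta)$. Consequently
$$\dot p(\xi)=-R_0(\zeta,\eta)-ab,$$
$$X=aG_0\eta-bG_1\zeta-W(z,\eta,\zeta,\cdot),\qquad Y=W(\zeta,\zeta,\eta,\eta)-G_0(\eta)G_1(\zeta).$$
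This proves (5.4).

### 5.4. A family of barriers

For $e\ne0$ in $\mathbb R^{n-1}$, put $W_e=W(e,e,e,e)\geq0$ and $\ell(z)=-2W(e,e,e,z)/W_e$. Quotients by $W_e$ are read as $0$ when $W_e=0$. Define
$$\Phi_e(\omega)=2\int_0^1(1-\tau)\,P_{zz}\big(x,y,z+\tau\ell(z)e\big)(e,e)\,d\tau .$$
Since $P_z=0$,
$$\ell(z)^2\Phi_e=2\big[P(x,y,z+\ell(z)e)-P(x,y,z)\big].$$
Where $\ell(z)=0$ we have $\Phi_e=R(e,e)$. Thus $\Phi_e$ has property 1.

Along the radial line, $\Phi_e=tG_1(e)+O(t^2)$. Along (5.2), for $Z=O(s)$,
$$P_{zz}(0,y,Z)=y_nG_1+\tfrac12W(Z,Z,\cdot,\cdot)+O(s^3).$$
So $\Phi_e$ has property 2. Integrating in $\tau$, its second derivatives along the lines in $p$ and in $q$ are
$$\begin{aligned}h^p_e(\eta)&=W(e,e,\eta,\eta)-\frac23\frac{W(e,e,e,\eta)^2}{W_e}-G_0(\eta)G_1(e),\\h^q_e(\eta)&=W(e,e,\eta,\eta)-\frac23\frac{W(e,e,e,\eta)^2}{W_e}-G_1(\eta)G_0(e).\end{aligned}\tag{5.5}$$
It remains to find a finite sum of the $\Phi_e$ for which both forms are negative definite.

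**Case 1: $G_0$ and $G_1$ are not proportional.** Let $\gamma_-<\gamma_+$ be the extreme eigenvalues of $G_0$ relative to $G_1$, with eigenspaces $F_\pm$. For $e\in F_+$, $\eta\notin F_+$ and $\epsilon>0$, put
$$B=(\gamma_++\epsilon)G_1-G_0>0,\qquad\zeta=e-\frac{B(e,\eta)}{B(\eta,\eta)}\,\eta .$$
Then $B(\zeta,\eta)=0$, and $\zeta\to e$ as $\epsilon\downarrow0$. Apply (5.4) with $z=0$ and $a=b=0$ to both $(\zeta,\eta)$ and $(\eta,\zeta)$. In the limit,
$$W(e,e,\eta,\eta)\le\min\{G_0(\eta)G_1(e),\ G_1(\eta)G_0(e)\}.\tag{5.6}$$
By continuity this holds for every $\eta$. By symmetry it also holds for $e\in F_-$.

Hence $h_e^p\le0$ and $h_e^q\le0$ for all nonzero $e\in F_+\cup F_-$. For each $\eta\neq0$, one of the numbers $h^p_e(\eta)$ is negative:

- If $\eta\notin F_-$, take any nonzero $e\in F_-$. Then $G_1(\eta)G_0(e)<G_0(\eta)G_1(e)$, and (5.6) applies.
- If $\eta\in F_-$, take $e=\eta$. Then $h_e^p(e)=W_e/3-G_0(e)G_1(e)<0$, by (5.6).

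The same argument with $F_+$ treats $h^q$. By compactness of the unit sphere, a finite sum of the $\Phi_e$ has property 3.

**Case 2: $G_0$ and $G_1$ are proportional.** Choose the inner product on $\mathbb R^{n-1}$ so that $G_0=\lambda I$ and $G_1=\lambda^{-1}I$. Let the unit vector $e$ maximize $W_e$, and put $\sigma=W_e$. The conditions for a maximum give
$$W(e,e,e,\cdot)=\sigma e,\qquad W(e,e,\eta,\eta)\le\tfrac\sigma3|\eta|^2\quad\text{for }\eta\perp e .$$
So both forms in (5.5) are at most $(\sigma/3-1)|\eta|^2$. We must show that $\sigma<3$, and may assume $\sigma>0$.

Take $z=e$ and $B=\frac32\sigma I$. Up to a constant, the function (5.3) is
$$F(Z)=Q(Z)-\tfrac\sigma{24}-\tfrac\sigma6\,e\cdot(Z-e)+\tfrac34\sigma|Z-e|^2 .$$
By Banach's theorem [Ba], the norm of a symmetric multilinear form on a Euclidean space is attained on the diagonal. Hence $D^2Q(Z)\ge-\frac\sigma2|Z|^2I$, and $D^2F\ge\frac38\sigma I$ for $|Z-e|\le\frac12$. For $|Z-e|\ge\frac12$, the inequality $Q\ge0$ gives $F\ge\sigma/16$.

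Since $F(e)=0$ and $DF(e)=0$, the point $e$ is the unique minimizer, and it is nondegenerate. Also $R_0e=2\sigma e$.

Apply (5.4) with $\zeta=\eta=e$, $a=\sqrt{2\sigma}/\lambda$ and $b=-\lambda\sqrt{2\sigma}$. It gives
$$\sigma-1\le\frac{(2\sqrt{2\sigma}-\sigma)^2}{\sigma}=8-4\sqrt{2\sigma}+\sigma .$$
Thus $\sigma\le81/32<3$. This proves Lemma 10. ∎

**Proof of Proposition 5.** If $\Sigma\cap\mathcal K$ is nonempty, let $\omega_0$ maximize $H$ on it. Lemma 10 excludes $k=n-1$. Otherwise, either $k<n/2$, or both $\omega_0$ and its reversal lie in $\mathcal K^*$. Lemma 9 excludes both possibilities. ∎

## 6. Proof of Theorem 1

Under strict MTW, the reduction of smoothness to a lower bound on $|\det J|$ is in [De]. For weak MTW we use the computation of Trudinger and Wang [TW]. By (2.2), the function $H$ supplies the global barrier that this computation needs.

### Second derivatives

Let $u$ be a regular potential whose densities satisfy (1.1). It solves
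$$\log\det w=\beta(x,\nabla u),\qquad\beta(x,p)=\log f(x)-\log g(\exp_xp)-\log|\det J|.\tag{6.1}$$
The matrix $JA$ is the horizontal derivative of $\exp$, so $A$ extends smoothly wherever $J$ is invertible. By Proposition 5, all derivatives of $A$ are bounded on $\Sigma$. There we also have $|\beta|+|D\beta|\le C$ and $D^2\beta\ge-C$, in fixed charts. By (2.1), $\operatorname{tr}w+\operatorname{tr}w^{-1}\le C\mathcal T$.

Write $A_{ij,l}$ and $\beta_l$ for derivatives in $p_l$. As $L$ linearizes (6.1),
$$Lh=w^{ij}(h_{ij}+A_{ij,l}h_l)-\beta_lh_l .$$

Maximize $\log w(\xi,\xi)+NH$ over unit vectors $\xi$, where $N$ is a large constant. At the maximum, diagonalize $w$ in an orthonormal frame with $e_1=\xi$, and extend the frame by radial parallel transport. Put $\lambda=w_{11}$. We may assume $\lambda\ge1$.

The covariant derivatives $u_{ijl}$ are symmetric up to $O(1)$, and $u_{11ii}=u_{ii11}+O(\lambda)$. Differentiating the definition of $w$ gives, for each fixed $i$,
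$$\begin{aligned}w_{ij;l}&=u_{ijl}+O(\lambda),\\w_{11;ii}&=u_{11ii}+A_{11,l}u_{lii}+O\big((1+w_{ii})^2\big),\\w_{ii;11}&=u_{ii11}+A_{ii,l}u_{l11}+\lambda^2A_{ii,11}+O(\lambda).\end{aligned}$$
Put $S=\sum_{i,j}w^{ii}w^{jj}w_{ij;1}^2$. Differentiating (6.1) once and twice gives
$$\sum_iw^{ii}w_{ii;l}=O(\lambda),\qquad\sum_iw^{ii}w_{ii;11}\ge S+\beta_lu_{l11}-C\lambda^2 .$$
In particular $\sum_iw^{ii}u_{lii}=O(\lambda\mathcal T)$.

MTW gives $A_{ii,11}\le0$ for $i>1$, while $w^{11}\lambda^2A_{11,11}=O(\lambda)$. In $Lw_{11}$, the terms containing $u_{l11}$ cancel up to $O(\lambda\mathcal T)$. Hence
$$Lw_{11}\ge S-C\lambda\mathcal T .$$
Since $w_{i1;1}=w_{11;i}+O(\lambda)$,
$$\frac S\lambda\ge\frac1{\lambda^2}\Big(w^{11}w_{11;1}^2+2\sum_{i>1}w^{ii}w_{i1;1}^2\Big)\ge|\nabla\log w_{11}|_w^2-C\mathcal T .$$
Therefore $L\log w_{11}\ge-C\mathcal T$.

At the maximum, (2.2) now gives $0\ge(N-C)\mathcal T-CN$. Choosing $N>C$ bounds $\lambda\le\mathcal T$ there, and hence bounds $w$ everywhere. By (6.1),
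$$C^{-1}I\le w\le CI.$$

### Higher regularity and the cut locus

Equation (6.1) is now concave and uniformly elliptic. The functions $A(x,\nabla u)$ and $\beta(x,\nabla u)$ are uniformly Lipschitz in $x$. The Evans–Krylov–Caffarelli estimate for concave uniformly elliptic equations with Hölder data [CC, Theorems 6.6 and 8.1] gives $\|\nabla u\|_{C^{1,\alpha}}\le C$.

So the regular potentials with data (1.1) are precompact in $C^2$, modulo constants. Let $u$ be a limit, and let $y=\exp_x\nabla u(x)$. Then $x$ minimizes $u+c(\cdot,y)$.

If $p'$ is any minimizing velocity from $x$ to $y$, then $-p'$ is a supergradient of $c(\cdot,y)$ at $x$. Hence $p'=\nabla u(x)$. The minimizing geodesic is thus unique, and it is nonconjugate by Proposition 5. So $(x,\nabla u(x))\in\mathcal I$.

This proves the quantitative assertions of Theorem 1 for regular potentials.

### Existence of a regular potential

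Put $g_s=(1-s)f+sg$ and $\nu_s=g_s\mathrm{vol}$. These data satisfy (1.1) with a common $K$. Consider the set of $s\in[0,1]$ for which a regular potential transports $\mu$ to $\nu_s$. It contains $0$, with $u=0$. It is closed by the preceding estimates and Schauder theory.

For openness, consider $u\mapsto T^*\nu_s/\mu-1$ near a regular potential. It maps $C^{2,\alpha}/\mathbb R$ to the $C^\alpha$ functions of $\mu$-mean zero. Its derivative at a solution is $L$, which is an isomorphism between these spaces. The implicit function theorem gives solutions for nearby $s$. They are smooth, have $w>0$, and have their graphs in $\mathcal I$.

It remains to check global minimality. For a regular potential, any minimizer $x'$ of $u+c(\cdot,Tx)$ satisfies $Tx'=Tx$, and so equals $x$. The minimum is therefore unique and nondegenerate. By compactness this persists, uniformly in $x$, under $C^2$-small changes of $u$. The nearby solutions are thus regular.

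Hence a regular potential exists for $s=1$, and its map is the optimal one. ∎

## 7. Proof of Theorem 3

**Regularity.** Let $\pi$ be an equilibrium. Put
$$\psi(y)=\int\phi(y,z)\,d\nu(z),\qquad v(y)=\max_x\,[\varphi(x)-c(x,y)].$$
The function $\psi$ is smooth, and $v$ is Lipschitz and semiconvex. By (1.2), $\chi(g)+\psi\ge v$ almost everywhere, with equality $\nu$-almost everywhere. Thus $g>0$ almost everywhere, and
$$g=\chi^{-1}(v-\psi).\tag{7.1}$$

In particular, $\log g$ is Lipschitz and semiconvex. Mollifying in charts and normalizing gives smooth positive probability densities $g_j\to g$ uniformly, with $|\nabla\log g_j|\le K$ and $\nabla^2\log g_j\ge-K$ for some $K$.

Apply Theorem 1 with *source* $g_j$ and *target* $f$. Modulo constants, a subsequence of the potentials converges in $C^2$ to some $\tilde v\in C^{2,\alpha}$. The graph of $\nabla\tilde v$ lies in $\mathcal I$. The map $\exp\nabla\tilde v$ is an optimal diffeomorphism from $\nu$ to $\mu$.

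The plan $\pi$ is concentrated on the set where $\varphi(x)-c(x,y)=v(y)$. So it is optimal, and for almost every $y$ the vector $\nabla v(y)$ is a minimizing velocity from $y$ to $x$. Uniqueness of the optimal map gives $\nabla v=\nabla\tilde v$ almost everywhere.

Thus $v$ is a $C^{2,\alpha}$ elliptic solution of
$$\big|\det d_{\nabla v}\exp_y\big|\,\det\big(\nabla^2v+A(y,\nabla v)\big)=\frac{\chi^{-1}(v-\psi)}{f(\exp_y\nabla v)} .$$
This equation is smooth in all its arguments. By Schauder theory $v$ is smooth, and hence so are $g$ and the map.

**Existence.** Let $\Xi'=\chi^{-1}$ and $v^c(x)=\max_y[-c(x,y)-v(y)]$. For $\psi\in C(M)$, consider the strictly convex functional
$$v\mapsto\int v^c\,d\mu+\int\Xi(v-\psi)\,d\mathrm{vol}$$
on $C(M)$. Replacing $v$ by the uniformly Lipschitz function $v^{cc}\le v$ does not increase it. It is coercive in additive constants, because $\Xi'$ has range $(0,\infty)$. So it has a unique minimizer $v_\psi$, which depends continuously on $\psi$ by compactness.

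The first variation of $\int v^c\,d\mu$ is $-(\exp\nabla v^c)_\#\mu$ [Mc]. Hence $\exp\nabla v_\psi^c$ transports $\mu$ to
$$\nu_\psi=\chi^{-1}(v_\psi-\psi)\,\mathrm{vol}.$$
The map $\psi\mapsto\int\phi(\cdot,z)\,d\nu_\psi(z)$ is continuous and has relatively compact range in $C(M)$. By Schauder's theorem it has a fixed point. The corresponding plan satisfies (1.2) with $\varphi=-v_\psi^c$. ∎
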